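\documentclass{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tO}{\widetilde{O}}

\title{Multichannel Encoding of Bit Streams: Explicit Tree Codes over a Constant Alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the online encoding of an infinite stream of bits against adversarial noise. The counterpart of a good block code in this setting is a tree code: once two streams diverge, their encodings must differ in a constant fraction of the subsequent positions. Schulman proved in 1993 that such codes exist over a constant alphabet. Known explicit constructions, however, have either a growing alphabet or a vanishing distance. For every $\varepsilon>0$ we construct an explicit infinite tree code with distance $1-\varepsilon$ over an alphabet that depends only on $\varepsilon$. Its first $m$ symbols can be encoded, and decoded up to half the distance, in deterministic time $m(\log m)^{O(1)}$. The encoder resembles a multichannel scheme for sampling pulse streams. It computes Fourier coefficients of the data over windows of all dyadic lengths and mixes them into a constant number of channels. We show that with suitable weights the mixture can be undone one digit at a time. As an application we obtain a deterministic, efficient, constant-rate simulation of interactive protocols that tolerates a constant fraction of adversarial errors.
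\end{abstract}

\section{Introduction}
An error-correcting code is normally applied to a message that is known in full before transmission begins. This is not always possible. In an interactive protocol each message depends on the preceding replies \cite{Sch96}, and in a control loop each measurement has to be sent as it is taken \cite{SM06}. The encoder must then work online, and its new symbols must keep protecting all of the earlier data.

Schulman introduced \emph{tree codes} for this purpose \cite{Sch93,Sch96}. A tree code emits one symbol for each input bit. It has distance $\delta$ if, from the moment that two inputs diverge up to any later time, their encodings differ in at least a $\delta$ fraction of the positions. He showed that for every $\delta<1$ an alphabet of constant size suffices. The proof is nonconstructive, and finding a code with these parameters that can be encoded in polynomial time became a central open problem of interactive coding \cite{Gel17,CHS18}. Efficient decoding is a further open problem \cite{NW20}.

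Several constructions approach this goal for streams of length $n$. Evans, Klugerman and Schulman \cite{EKS} obtained constant distance with an alphabet of size $n^{O(1)}$. Braverman \cite{Bra12} obtained a constant alphabet, with construction time $2^{O(n^{\gamma})}$ for any fixed $\gamma>0$. Gelles et al.\ \cite{GHKRW16} obtained a constant alphabet with distance $\Omega(1/\log n)$. Cohen, Haeupler and Schulman \cite{CHS18} reduced the alphabet to $(\log n)^{O(1)}$ at constant distance. The best unconditional parameters that we know of are due to Ben Yaacov, Cohen and Yankovitz \cite{BCY22}. They achieve distance $\delta$ with an alphabet of size $(\log n)^{O(\sqrt\delta)}$, and distance $\Omega(1/(\log\log n)^2)$ with a constant alphabet.

Candidates with constant alphabet and distance were proposed in \cite{MS14,BCN21}, but their analysis rests on unproved conjectures. For the code of \cite{CHS18}, the polynomial-time decoder of \cite{NW20} corrects only a vanishing fraction of errors. As far as we are aware, no explicit tree code has been proved to have both constant alphabet and constant distance, even without a decoder.

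In this paper we construct such codes and decode them. We first treat a finite stream that is grouped into frames of $O(\log^2n)$ bits. We compute Fourier coefficients of this stream, over a finite field, on windows of every dyadic length. Sending each coefficient in its own channel would cost a factor $\log n$ in rate. We instead mix the coefficients into a constant number of channels, and show that the receiver can separate them again.

We then pass to single bits and to infinite streams. The main result, Theorem~\ref{thm:main}, gives an infinite tree code with any prescribed distance $\delta<1$ over a constant alphabet. Encoding takes near-linear time. So does decoding, which succeeds whenever every suffix of the received word has less than a $\delta/2$ fraction of errors.

The architecture resembles the sampling scheme of Gedalyahu, Tur and Eldar \cite{GTE11}. Each of their channels modulates the signal and integrates it over a finite window, which produces a known mixture of Fourier coefficients. The mixture is inverted digitally, and a sparse signal is then found by spectral estimation. That work concerns analog pulse streams and does not consider online codes. Our new ingredient is a choice of mixing weights, with a matching order of elimination, that lets all window lengths share the same channels.

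Section~\ref{sec:frames} develops the mixing scheme for frames. Section~\ref{sec:bits} turns it into an infinite tree code, and Section~\ref{sec:inter} applies this code to interactive communication. Section~\ref{sec:related} compares our method with earlier ones.

\section{Finite Streams of Frames}\label{sec:frames}
\subsection{Problem Formulation}
Logarithms are to base $2$, and intervals of indices contain integers only. We write $\tO(m)$ for $m(\log 2m)^{O(1)}$. Constants in running times may depend on the target distance. All algorithms are deterministic and run on a random access machine.

A \emph{tree code} of depth $n\le\infty$ and width $w$ maps bits $x_1,x_2,\ldots$ to symbols $y_1,y_2,\ldots\in\{0,1\}^w$, up to time $n$, so that $y_\nu$ depends only on $x_1,\ldots,x_\nu$. It has \emph{distance} $\delta$ if the following holds. Whenever two messages first differ at time $\mu$, and $\mu\le m\le n$, their encodings differ at no fewer than $\delta(m-\mu+1)$ of the times in $[\mu,m]$.

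The channel may erase a symbol or replace it by another. The \emph{cost} $e_\nu$ at time $\nu$ is $0$ if $y_\nu$ arrives intact, $1$ if it is erased, and $2$ if it is replaced. We call a time $m$ \emph{$\delta$-clean} if
\begin{equation}\label{eq:clean}
\sum_{\nu=m-D+1}^{m}e_\nu<\delta D\qquad\text{for all }1\le D\le m.
\end{equation}
A \emph{$\delta$-decoder} receives the first $m$ channel outputs and returns $m$ bits, which must equal $x_1,\ldots,x_m$ whenever $m$ is $\delta$-clean. Our goal is an infinite code of constant width with a fast $\delta$-decoder.

Our symbols will consist of several components. The cost of a component is at most the cost of the symbol, so a clean time is clean for each component. We will also use the following inequality. If one received word has costs $e_\nu$ and $e'_\nu$ relative to two transmitted words, then
\begin{equation}\label{eq:triangle}
e_\nu+e'_\nu\ge2\quad\text{wherever these two words differ.}
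\end{equation}

\begin{proposition}\label{prop:basic}
Let $0<\delta\le1$.
\begin{enumerate}
\item At most $\delta^{-1}\sum_{\nu\le m}e_\nu$ of the times in $[1,m]$ fail to be $\delta$-clean.
\item A tree code with a $\delta$-decoder has distance $\delta$.
\item For a tree code with distance $\delta$, exhaustive search is a $\delta$-decoder.
\end{enumerate}
\end{proposition}
\begin{proof}
1) Take the last time in $[1,m]$ that is not clean, and an interval ending there that violates \eqref{eq:clean}. Repeat to the left of this interval. The resulting intervals are disjoint and cover all times that are not clean. Each has cost at least $\delta$ times its length.

2) Let two messages first differ at time $\mu$, and erase all positions where their encodings differ. The received word and the costs are the same for both messages. No time in $[\mu,m]$ is clean, since the decoder cannot return both. By part~1 there are at least $\delta(m-\mu+1)$ erasures up to time $m$, and none precedes $\mu$.

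3) Suppose that $m$ is clean relative to two messages that first differ at $\mu\le m$. By \eqref{eq:triangle} their two costs on $[\mu,m]$ add up to at least $2\delta(m-\mu+1)$. This contradicts \eqref{eq:clean}, so at most one message passes the test.
\end{proof}

\subsection{Relation to Spectral Estimation}
Let $\F$ be the field with $2^f$ elements, and let $\omega$ generate its multiplicative group. Let $W$ be a set of consecutive integers and let $R\subseteq[0,2^f-1)$, with $|R|\ge|W|$. Modulating amplitudes $a_j\in\F$ and summing over the window $W$ gives the Fourier coefficients
\begin{equation}\label{eq:rs}
z_i=\sum_{j\in W}a_j\omega^{ij},\qquad i\in R.
\end{equation}
Up to known nonzero factors, these are the values of a polynomial of degree less than $|W|$ at the distinct points $\omega^i$. They therefore form a Reed--Solomon codeword, in a code with minimum distance
\[
\Delta=|R|-|W|+1.
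\]

Corrupted coefficients form a sparse stream of pulses. Their syndromes are sums of exponentials, and locating them is the finite-field version of Prony's method \cite{Wolf67}. We use two standard algorithms. A polynomial of degree less than $N$ can be evaluated at $N$ points in time $Nf^{O(1)}$, for $N\le2^f$ \cite{GG13}. The amplitudes in \eqref{eq:rs} can be recovered in time $|R|f^{O(1)}$ whenever twice the number of errors plus the number of erasures is less than $\Delta$ \cite{Gao03}.

We will need Forney's soft version of this decoder \cite{For66}. Suppose that we have estimates $\hat z_i$ with \emph{reliabilities} $\alpha_i\in[0,1]$. For a codeword $z$, define
\[
J(z)=\sum_{i:\,z_i=\hat z_i}(1-\alpha_i)+\sum_{i:\,z_i\ne\hat z_i}(1+\alpha_i).
\]
A position where two codewords differ contributes at least $2$ to the sum of their values of $J$. Hence at most one codeword has $J(z)<\Delta$.

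To find it, choose $\theta\in[0,1)$ and erase the positions with $\alpha_i\le\theta$. Averaged over $\theta$, twice the number of errors plus the number of erasures equals $J(z)$. Some threshold therefore brings this count below $\Delta$. If the reliabilities take $V$ distinct values, there are at most $V+1$ erasure sets to try. We thus have the following.

\begin{proposition}\label{prop:soft}
If the word \eqref{eq:rs} satisfies $J(z)<\Delta$, then its amplitudes can be recovered in time $V|R|f^{O(1)}$.
\end{proposition}

\subsection{Direct Multichannel Encoding}\label{sec:direct}
Fix an integer $k\ge3$, and put
\[
K=2^k,\qquad Q=2k+1.
\]
A \emph{frame} consists of $f$ elements of $\F$, which we call its \emph{digits}. We write frame number $j\ge0$ as a polynomial in an indeterminate $t$,
\[
a_j(t)=\sum_{\ell=0}^{f-1}a_{j,\ell}\,t^\ell .
\]
The digits with a given index $\ell$ form \emph{layer} $\ell$. We set $a_{j,\ell}=0$ for $\ell\notin[0,f)$.

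For each \emph{scale} $0\le s\le f$, divide the frames into windows
\[
W_{s,u}=\{j\ge0:\lfloor j/2^s\rfloor=u\},
\]
which are empty for $u<0$. The Fourier coefficients of a window are
\begin{equation}\label{eq:X}
X_{s,u}[i]=\sum_{j\in W_{s,u}}a_j(t)\,\omega^{ij}\in\F[t].
\end{equation}

The direct scheme has one channel for each scale $s$ and each delay $d\in[2,2K)$. During frame $i$, this channel carries $X_{s,\lfloor i/2^s\rfloor-d}[i]$. Since $d\ge2$,
\begin{equation}\label{eq:lag}
j\in W_{s,\lfloor i/2^s\rfloor-d}\quad\Longrightarrow\quad i-j>2^s .
\end{equation}
In particular, everything sent during frame $i$ is determined by earlier frames.

Suppose that frames $0,\ldots,M-1$ have passed, where $M<2^f$. Define the \emph{age} and the \emph{level} of frame $j$ by
\[
A_j=M-j,\qquad \sigma_j=\lfloor\log A_j\rfloor .
\]
To recover a frame with $A_j\ge K$, we use
\begin{equation}\label{eq:choice}
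\begin{gathered}
s=\sigma_j-k,\qquad u=\lfloor j/2^s\rfloor,\\
R=\{i:(u+2)2^s\le i\le M-2^s\}.
\end{gathered}
\end{equation}
Then $K2^s\le A_j<2K2^s$ and $R\subseteq(j,M)$. Every $i\in R$ satisfies
\[
i\le j+A_j-2^s<(u+2K)2^s .
\]
Hence $d_i=\lfloor i/2^s\rfloor-u$ lies in $[2,2K)$, and $X_{s,u}[i]$ was sent with delay $d_i$. Each layer of these coefficients has the form \eqref{eq:rs}. Since $u2^s\le j$, the corresponding minimum distance satisfies
\begin{equation}\label{eq:dist}
\Delta=|R|-2^s+1\ge A_j-4\cdot2^s+2>(1-4/K)A_j .
\end{equation}

Thus the direct scheme protects a frame with a distance close to its age. Its drawback is that the number of channels grows linearly with $f$, and hence with the logarithm of the length of the stream.

\subsection{Mixing the Fourier Coefficients}\label{sec:mix}
We now add together all scales in the same residue class modulo $Q$, giving scale $s$ the weight $t^{f-s}$. For $0\le r<Q$ and $2\le d<2K$, channel $(r,d)$ carries
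\begin{equation}\label{eq:mix}
c_i^{r,d}=\sum_{\substack{0\le s\le f\\ s\equiv r\ (\mathrm{mod}\ Q)}}t^{f-s}\,X_{s,\lfloor i/2^s\rfloor-d}[i].
\end{equation}
Let $c_i$ denote the list of all these outputs. Each output has degree less than $2f$, so $c_i$ occupies at most $4QKf^2$ bits. This is a constant multiple of the size of a frame.

When a window is complete, its $O(K2^s)$ required coefficients can be computed layer by layer by fast evaluation. Hence $c_0,\ldots,c_{M-1}$ can be produced online in total time $Mf^{O(1)}$.

Suppose that the receiver knows the frames of age less than $K$. Suppose also that it has, for each $i<M$, an estimate $\hat c_i$ with reliability $\alpha_i\in[0,1]$. Put
\begin{equation}\label{eq:beta}
\beta_i=\begin{cases}1-\alpha_i,&\hat c_i=c_i,\\ 1+\alpha_i,&\hat c_i\ne c_i,\end{cases}
\end{equation}
and assume that
\begin{equation}\label{eq:hyp}
\sum_{i=j}^{M-1}\beta_i<(1-4/K)A_j\qquad\text{whenever }A_j\ge K .
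\end{equation}

We recover the remaining digits in an order that favors low layers and old frames. Give digit $(j,\ell)$ the \emph{rank}
\begin{equation}\label{eq:rank}
\pi(j,\ell)=\ell-2\sigma_j .
\end{equation}
At each step, choose an unknown digit $(j,\ell)$ of smallest rank, and define $s,u,R$ by \eqref{eq:choice}. For each $i\in R$, examine the coefficient of $t^{f-s+\ell}$ in channel $(s\bmod Q,\,d_i)$. Scale $s$ contributes to this coefficient exactly
\begin{equation}\label{eq:signal}
z_i=\sum_{j'\in W_{s,u}}a_{j',\ell}\,\omega^{ij'} .
\end{equation}
We claim that all other contributions are already known.

Consider a digit $(j',\ell')$ that contributes through a scale $s'\ne s$. Comparing powers of $t$ in \eqref{eq:mix} gives
\[
\ell'=\ell+s'-s .
\]
Its age is $A_{j'}=(M-i)+(i-j')$. The first term is at least $2^s$ because $i\in R$, and the second exceeds $2^{s'}$ by \eqref{eq:lag}. Hence $\sigma_{j'}\ge\max(s,s')$. Using $\sigma_j=s+k$, we obtain
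\begin{align}
\pi(j',\ell')-\pi(j,\ell)
&\le (s'-s)-2\max(s,s')+2(s+k)\nonumber\\
&=2k-|s-s'| .\label{eq:key}
\end{align}
Distinct scales in one channel differ by at least $Q=2k+1$, so the right side is negative. The digit $(j',\ell')$ therefore has smaller rank than every unknown digit, which proves the claim.

We can consequently subtract the other scales. To do so, run the encoder on the known digits, with the unknown digits and layer $\ell$ of $W_{s,u}$ set to zero, and subtract its output from $\hat c_i$. This leaves an estimate $\hat z_i$ of \eqref{eq:signal} that is correct whenever $\hat c_i$ is. By \eqref{eq:hyp} and \eqref{eq:dist},
\[
J(z)\le\sum_{i\in R}\beta_i<(1-4/K)A_j<\Delta .
\]
Proposition~\ref{prop:soft} then recovers all of layer $\ell$ of $W_{s,u}$, including the digit $(j,\ell)$. By induction, every digit that we declare known is correct.

It remains to count the steps. For each scale $s$, at most $K+1$ windows contain a frame of level $s+k$. Each layer of each such window is decoded at most once. There are therefore at most $(K+1)f(f+1)$ steps, each taking time $VMf^{O(1)}$. If some step finds no codeword, we stop with an arbitrary output. We have proved the following theorem.

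\begin{theorem}\label{thm:frames}
Let $M<2^f$, and encode the frames $a_0,\ldots,a_{M-1}$ by \eqref{eq:mix}. Each $c_i$ has at most $4QKf^2$ bits and depends only on frames before $i$. All outputs can be computed online in time $Mf^{O(1)}$.

Suppose that we are given the frames of age less than $K$, together with estimates $\hat c_i$ whose reliabilities take at most $V$ values and satisfy \eqref{eq:hyp}. Then all $M$ frames can be recovered in time $VMf^{O(1)}$.
\end{theorem}

\section{Streams of Bits}\label{sec:bits}
Theorem~\ref{thm:frames} leaves two tasks. The most recent data must be supplied separately, and each $c_i$ must be sent in symbols of constant width. A much shorter tree code performs both.

\subsection{Very Short Streams}
For very small depth we search for the code, using Schulman's convolutional ensemble \cite{Sch96}. Given vectors $g_0,\ldots,g_{n-1}\in\{0,1\}^{3K}$, let
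\[
y_\nu=\sum_{\mu\le\nu}x_\mu\,g_{\nu-\mu}\pmod 2 .
\]
The code is linear and shift invariant. It therefore has distance $1-1/K$ if, for every $D\le n$ and every $x\in\{0,1\}^D$ with $x_1=1$, at most $D/K$ of the symbols $y_1,\ldots,y_D$ vanish.

Choose the vectors $g_\nu$ uniformly at random. For such an $x$, the symbol $y_\nu$ equals $g_{\nu-1}$ plus a function of the earlier vectors. The symbols are thus independent and uniform. More than $D/K$ of them vanish with probability at most $2^D2^{-3D}$. Summing over $x$ and $D$ bounds the probability of failure by
\[
\sum_{D\ge1}2^{D-1}2^{-2D}=\tfrac12 .
\]
A good choice therefore exists, and we take the first one found by exhaustive search. Part~3 of Proposition~\ref{prop:basic} supplies the decoder.

\begin{proposition}\label{prop:short}
For each finite $n$ there is a tree code of depth $n$ and width $3K$ with a $(1-1/K)$-decoder. Construction, encoding and decoding take time $2^{O(n)}$.
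\end{proposition}

\subsection{Extending the Depth}\label{sec:extend}
Given a target depth $n$, put
\[
f=\lceil\log(n+1)\rceil,\qquad B=f^2,\qquad \Lambda=KB .
\]
Let $\mathcal T$ be a tree code of depth $2\Lambda$ and width $w$ with a $\delta$-decoder, where $0<\delta\le1$. Assume that constructing it, encoding a whole message and decoding each take time at most $\tau$. We build a code of depth $n$ with a $\delta'$-decoder, where
\[
\delta'=(1-6/K)\delta .
\]

\subsubsection{A block code for one frame}
Let $B_0=\lceil B/K\rceil$. A string of $4QK^2B_0$ bits can hold any $c_i$. Split such a string into $4QK^2$ pieces of length $B_0$. Pad each piece with zeros to length $B$, encode it with $\mathcal T$, and send the results in parallel. This is a block code of length $B$ and width $4QK^2w$.

Distinct strings differ within the first $B_0$ bits of some piece, and $B-B_0+1>(1-1/K)B$. By part~2 of Proposition~\ref{prop:basic}, the minimum distance is at least
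\[
\Delta_0=\delta(1-1/K)B .
\]
By \eqref{eq:triangle}, at most one codeword has total cost less than $\Delta_0$ relative to a received block.

If there is such a codeword, we can find it. By part~1 of Proposition~\ref{prop:basic}, fewer than $(1-1/K)B$ times fail to be $\delta$-clean relative to it. Some time in $[B_0,B]$ is therefore clean, and at this time the decoder of $\mathcal T$ returns all the pieces. We try every time in $[B_0,B]$, encode the resulting candidate, and accept it if its cost is less than $\Delta_0$. If no candidate is accepted, we report failure.

\subsubsection{Encoding}
The new code has two components.

The \emph{short-range component} starts a fresh copy of $\mathcal T$ every $\Lambda$ steps. Copy $v\ge0$ encodes the bits at times $(v\Lambda,(v+2)\Lambda]$. At most two copies are active at once, so width $2w$ suffices.

The \emph{long-range component} regards the bits at times $(jB,(j+1)B]$ as the frame $a_j$. During frame $i$ it sends the block encoding of $c_i$, truncated at time $n$ if necessary. This is an online rule, because $c_i$ depends only on earlier frames.

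\subsubsection{Decoding}
Suppose that $m$ is $\delta'$-clean, and let $M=\lfloor m/B\rfloor$ be the number of complete frames. Note that $M\le n<2^f$.

First decode copy $v=\max(0,\lceil m/\Lambda\rceil-2)$ of the short-range component. The time $m$ is $\delta$-clean for this copy, so we obtain the last $\min(m,\Lambda)$ bits. These include the incomplete frame and all frames of age less than $K$.

Next apply the block decoder to each frame $i<M$ of the long-range component. If it accepts a codeword of cost $\hat E_i$, read $\hat c_i$ from this codeword and put $\alpha_i=1-\hat E_i/\Delta_0$. If it fails, choose $\hat c_i$ arbitrarily and put $\alpha_i=0$. The reliabilities take at most $B+1$ values.

Let $E_i$ be the cost of the block that was actually sent. We claim that the quantity in \eqref{eq:beta} satisfies
\begin{equation}\label{eq:betabound}
\beta_i\le E_i/\Delta_0 .
\end{equation}
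There are three cases.
\begin{itemize}
\item If the decoder fails, then $E_i\ge\Delta_0$ and $\beta_i=1$.
\item If it accepts the transmitted block, then $\beta_i=E_i/\Delta_0$.
\item If it accepts another block, then $E_i+\hat E_i\ge2\Delta_0$ by \eqref{eq:triangle}. Hence $\beta_i\le2-\hat E_i/\Delta_0\le E_i/\Delta_0$.
\end{itemize}

Now let $A_j\ge K$. Applying \eqref{eq:clean} to the times $(jB,m]$ gives
\[
\sum_{i=j}^{M-1}E_i<\delta'(A_j+1)B\le\delta'(1+1/K)A_jB .
\]
Together with \eqref{eq:betabound}, this yields
\[
\sum_{i=j}^{M-1}\beta_i<\frac{(1-6/K)(1+1/K)}{1-1/K}\,A_j\le(1-4/K)A_j .
\]
This is \eqref{eq:hyp}, so Theorem~\ref{thm:frames} recovers the remaining frames.

Encoding and decoding make $O(n)$ calls to the algorithms of $\mathcal T$ and otherwise take time $\tO(n)$. An irreducible polynomial defining $\F$, and a generator $\omega$, can be found by search in time $2^ff^{O(1)}=\tO(n)$. The outcome of this subsection is as follows.

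\begin{proposition}\label{prop:extend}
Suppose that a tree code of depth $2K\lceil\log(n+1)\rceil^2$ and width $w$ has a $\delta$-decoder, and that its algorithms run in time $\tau$. Then there is a tree code of depth $n$ and width $(2+4QK^2)w$ with a $(1-6/K)\delta$-decoder, whose algorithms run in time $\tO(n)\tau$.
\end{proposition}

\subsection{Infinite Streams}
For a finite depth $n$, define $n_0=n$ and
\[
n_{h+1}=2K\lceil\log(n_h+1)\rceil^2 .
\]
As $n$ grows, $n_3=O((\log\log\log n)^2)$, so $2^{O(n_3)}=O(\log n)$. Start with the code of depth $n_3$ from Proposition~\ref{prop:short}, and apply Proposition~\ref{prop:extend} three times. The codes of depth $n_2$ and $n_1$ run in time polylogarithmic in $n$. The final code has depth $n$, running time $\tO(n)$ and width
\[
w_1=3K(2+4QK^2)^3 .
\]
It has a $\delta_1$-decoder, where
\[
\delta_1=(1-1/K)(1-6/K)^3\ge1-19/K .
\]

Let $\mathcal T_p$ be this code for $n=2^p$, and put $p(\nu)=\lceil\log\nu\rceil$. At time $\nu$, the infinite code sends the $\nu$th symbols of
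\[
\mathcal T_{p(\nu)},\ \mathcal T_{p(\nu)+1},\ \ldots,\ \mathcal T_{p(\nu)+k},
\]
each applied to the message from its first bit. The width is $(k+1)w_1$. Only codes of depth less than $2Km$ are used up to time $m$, so the total encoding time is $\tO(m)$.

To decode at time $m$, use $\mathcal T_p$ with $p=p(m)$. Its symbols were sent at all times $\nu\le m$ except those with $\nu\le2^{p-k-1}$, and $2^{p-k-1}<m/K$. Treat the missing symbols as erasures. A suffix that contains one of them has length $D>(1-1/K)m$, so they add less than $D/(K-1)\le2D/K$ to its cost. Hence, if $m$ is $(1-21/K)$-clean for the infinite code, then it is $\delta_1$-clean for $\mathcal T_p$, and decoding succeeds.

We finally take $K$ to be the least power of two with $K\ge21/\varepsilon$. The width is then $O(K^7k^4)$, and part~2 of Proposition~\ref{prop:basic} gives the distance. This completes the proof of our main result.

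\begin{theorem}\label{thm:main}
For every $0<\varepsilon<1$ there is an infinite tree code with binary input, distance $1-\varepsilon$, and width
\[
w=O\bigl(\varepsilon^{-7}\log^4(2/\varepsilon)\bigr),
\]
where the constant is absolute. It has the following properties.
\begin{enumerate}
\item A deterministic online algorithm produces its first $m$ symbols in total time $\tO(m)$, including all preprocessing.
\item A deterministic algorithm recovers $x_1,\ldots,x_m$ from the first $m$ received symbols in time $\tO(m)$, provided that in every suffix of length $D$, twice the number of errors plus the number of erasures is less than $(1-\varepsilon)D$.
\end{enumerate}
\end{theorem}

\section{Interactive Communication}\label{sec:inter}
We now insert this code into a version of Schulman's rewinding simulation \cite{Sch96}. Consider a deterministic two-party protocol with $T$ bits, in which the transcript so far determines who speaks next. Extend it indefinitely by letting the first party send zeros.

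Each party keeps a string, initially empty, as its guess of the transcript. In each round it appends $0$, appends $1$, deletes the last bit, or waits. It announces this action using two parallel copies of the code of Theorem~\ref{thm:main}, with $\varepsilon=1/10$. Before acting, it decodes the other party's earlier actions and replays them, ignoring deletions from an empty string. This gives an estimate of the other party's string.

A party with string $v$ and estimate $v'$ acts as follows.
\begin{enumerate}
\item If $v=v'$, it appends its next protocol bit if it is the speaker after $v$, and waits otherwise.
\item If $v'$ is $v$ followed by one bit, and the other party speaks after $v$, it appends that bit.
\item If $v$ is $v'$ followed by one bit, and it is itself the speaker after $v'$, it waits.
\item In all other cases it deletes a bit if $|v|\ge|v'|$, and waits otherwise.
\end{enumerate}

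A party writes a bit at its own turn only through the first rule. The longest common prefix of the two actual strings $v_1,v_2$ is therefore a prefix of the true transcript. Denote its length by $L$. Call the state \emph{pending} if one string is the other followed by one bit, and this bit is at the turn of the party that holds it. Define
\[
\Phi=4L-|v_1|-|v_2|+2\cdot\mathbf 1[\text{pending}] .
\]
Initially $\Phi=0$, and always $\Phi\le2L+1$.

A round in which both estimates are correct increases $\Phi$ by at least $1$. Indeed, equal strings become pending, which takes $\Phi$ from $2L$ to $2L+1$. Pending strings become equal, which takes $\Phi$ from $2L+1$ to $2L+2$. In any other state, at least one bit beyond the common prefix is deleted and nothing is appended.

An arbitrary round decreases $\Phi$ by at most $8$. This is because $L$ falls by at most $1$, the total length grows by at most $2$, and the last term falls by at most $2$.

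Run $4T$ rounds, and suppose that at most $T/10$ of the $8T$ transmitted symbols are corrupted. The total cost in the two directions is at most $T/5$. By part~1 of Proposition~\ref{prop:basic}, at most $2T/9$ rounds begin with an incorrect estimate. At the end,
\[
\Phi\ge4T-9\cdot\frac{2T}{9}=2T,
\]
and hence $L\ge T$. Both strings then begin with the true transcript, which gives the following result.

\begin{theorem}\label{thm:inter}
Every deterministic two-party protocol with $T$ bits can be simulated deterministically with $8T$ symbols from a fixed alphabet, so that both parties obtain the transcript whenever at most a $1/80$ fraction of the symbols is corrupted. Each party runs in time $\tO(T^2)$ and makes $O(T)$ queries to the original protocol.
\end{theorem}

Writing each symbol in binary gives the same conclusion over a binary channel, with $O(T)$ bits and a smaller constant error fraction.

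\section{Related Work}\label{sec:related}
\subsection{Multichannel Sampling}
The direct and mixed schemes of Section~\ref{sec:frames} parallel the two schemes of \cite{GTE11}. There, mixing simplifies the hardware and guards against failed channels. The mixing matrix is left invertible, so there are at least as many channels as coefficients.

In \eqref{eq:mix}, mixing instead reduces the number of channels, and the outputs at one time do not determine the individual coefficients. Inversion is possible because the coefficients at all scales are functions of the same digits. By \eqref{eq:key}, the equations selected by the decoder form a block triangular system.

\subsection{Earlier Tree Codes}
The direct scheme is essentially the construction of \cite{EKS}, with Reed--Solomon codes on the dyadic windows. Grouping bits into frames, protecting frames with a block code, and restarting a short code to cover recent data all follow \cite{Bra12,CHS18}. Conditions on all suffixes, as in \eqref{eq:clean}, are standard in interactive coding \cite{BE17}.

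The main quantitative difference lies in the size of a frame. Pudl\'ak \cite{Pud16} showed that totally nonsingular triangular matrices give tree codes, and the code of \cite{CHS18} can be viewed as using the Pascal matrix. Its entries have a number of bits that is linear in the number of frames. Each step of the resulting recursion replaces the depth by roughly its square root. About $\log\log n$ steps are needed, and each enlarges the alphabet. Our frames have only $O(\log^2n)$ bits, so three steps reach a depth at which search is cheap.

Cohen, Schulman and Srivastava \cite{CSS25} observed that the earlier explicit codes expose a disagreement in windows at many scales at once. They proved that this \emph{immediacy} forces the rate to vanish. Our analysis requires no such property. It uses one scale at a time, selected by the rank \eqref{eq:rank}, and allows cancellation at the others.

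\subsection{Codes Based on Shifts}
Weighting data by powers of an indeterminate, and peeling from the lowest power, is the mechanism of ZigZag-decodable storage codes \cite{SG13}. Rapidly growing exponents are also used to construct superregular matrices for convolutional codes \cite{ANP13}. In these constructions the exponents separate individual entries, and they grow at least linearly with the length. In \eqref{eq:mix} they only have to separate scales, so they are at most $f=O(\log n)$. The Reed--Solomon code handles the entries within a scale.

\subsection{Efficient Interactive Coding}
Brakerski and Kalai \cite{BK12} gave an efficient constant-rate simulation against adversarial noise using randomness. The deterministic scheme of \cite{GHKRW16} treats random noise. Brakerski, Kalai and Saxena \cite{BKS20} showed how to obtain efficient deterministic schemes from tree codes that are only efficiently encodable. Theorem~\ref{thm:main} supplies such codes over a constant alphabet, and its decoder permits the short argument of Section~\ref{sec:inter}.

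\section{Conclusion}
We have constructed explicit infinite tree codes with any distance below $1$ over a constant alphabet. They can be encoded, and decoded up to half the distance, in deterministic near-linear time. The construction mixes windowed Fourier coefficients from all dyadic scales into a fixed number of channels, and separates them by a triangular elimination.

We did not optimize the constants. In particular, the width in Theorem~\ref{thm:main} is polynomial in $1/\varepsilon$, whereas exhaustive search achieves $O(1/\varepsilon)$. Attaining this width explicitly, and more generally the best tradeoff between rate and distance, is not addressed here.

\end{document}
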